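\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\p}{\partial}

\begin{document}

\title[Resolvent estimates beyond the Stein--Tomas range]{Uniform resolvent estimates for damped waves beyond the Stein--Tomas range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $L^p\to L^q$ resolvent estimates for the stationary damped wave operator on a compact manifold. On general manifolds, even without damping, the Euclidean bounds were known only when $q$ and $p'$ are both at least the Stein--Tomas exponent. We show that this restriction is necessary near the strip where the eigenvalues accumulate, which answers questions of Shao--Yao and Blair--Huang--Sire--Sogge. We then prove the estimates in a larger range of exponents, outside a strip widened by an explicit multiple of the maximal expansion rate of the geodesic flow. This multiple is sharp. Finally, the estimates hold in the full Kenig--Ruiz--Sogge range, on every manifold and outside some strip, if and only if the Fourier restriction conjecture is true.
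\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$, and let $a\in C^\infty(M;\R)$. We consider the stationary damped wave operator
\[
P(\tau)=-\Delta_g+2i\tau a(x)-\tau^2,\qquad \tau\in\C.
\]
Let $\Phi_t$ be the geodesic flow on $S^*M$, and put
\[
A_+=\lim_{T\to\infty}\sup_{S^*M}\frac1T\int_0^Ta\circ\Phi_t\,dt,\qquad
A_-=\lim_{T\to\infty}\inf_{S^*M}\frac1T\int_0^Ta\circ\Phi_t\,dt.
\]
As $|\Re\tau|\to\infty$, the imaginary parts of the eigenvalues of $P(\tau)$ can accumulate only in $[A_-,A_+]$, see \cite{Leb,Sj}. Given $\delta,L>0$ and a neighborhood $V$ of the set of eigenvalues with $|\Re\tau|\le L$, let
\[
\Pi_{\delta,V}=\{|\Re\tau|\ge L,\ \Im\tau\notin(A_--\delta,A_++\delta)\}\cup\big(\{|\Re\tau|\le L\}\setminus V\big).
\]
Our starting point is a theorem of Burq, Dos Santos Ferreira and Krupchyk.

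\begin{thm}[\cite{BDK}]\label{thm_BDK}
For each $\delta>0$ there is $L>0$ such that, for each $V$ and some $C=C(\delta,V)$,
\[
\|u\|_{L^{\frac{2n}{n-2}}(M)}\le C\|P(\tau)u\|_{L^{\frac{2n}{n+2}}(M)},\qquad u\in C^\infty(M),\quad\tau\in\Pi_{\delta,V}.
\]
\end{thm}

The case $a=0$ is due to Dos Santos Ferreira, Kenig and Salo \cite{DKS}, see also \cite{BSSY}. The other dual pairs of exponents, down to the Stein--Tomas exponent $q_c=\frac{2(n+1)}{n-1}$, are treated in \cite{BDK,FS}. For rough metrics and manifolds with boundary we refer to \cite{Cue}.

In Euclidean space the exponents need not be dual. By \cite{KRS,Gut}, the estimate
\begin{equation}\label{eq_main}
\|u\|_{L^q}\le C\langle\tau\rangle^{n(\frac1p-\frac1q)-2}\|P(\tau)u\|_{L^p}
\end{equation}
holds on $\R^n$, with $a=0$ and $|\tau|\ge1$, whenever
\begin{equation}\label{eq_range}
1<p<q<\infty,\qquad \frac2{n+1}<\frac1p-\frac1q\le\frac2n,\qquad q_*:=\min(q,p')>\frac{2n}{n-1}.
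\end{equation}
The uniform estimates are those on the Sobolev line $\frac1p-\frac1q=\frac2n$. On that line, and for $a=0$, Shao and Yao \cite{SY} proved \eqref{eq_main} on all compact manifolds when $q_*\ge q_c$, and asked whether this range is sharp. The whole Euclidean range is known on the sphere \cite{HS} and on the flat torus \cite{BHSS}. Blair, Huang, Sire and Sogge \cite[after Theorem 1.4]{BHSS} asked whether it holds on every compact manifold.

The answer involves the maximal expansion rate of the geodesic flow,
\[
\Lambda=\lim_{t\to\infty}\frac1t\log\sup_{S^*M}\|d\Phi_t\|.
\]
We say that \eqref{eq_main} \emph{holds with margin} $\delta_0\ge0$ if for each $\delta>\delta_0$ there is $L>0$ such that, for each $V$, it holds for all $u\in C^\infty(M)$ and $\tau\in\Pi_{\delta,V}$, with $C$ independent of $u$ and $\tau$. Thus Theorem \ref{thm_BDK} gives margin $0$ for one pair of exponents. Set
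\[
\kappa(q)=\max\Big(0,\frac{n+1}{q}-\frac{n-1}2\Big),\qquad q_0=\frac{2(3n+1)}{3n-3}.
\]
Then $\frac{2n}{n-1}<q_0<q_c$, and $\kappa(q)=0$ exactly when $q\ge q_c$. Our main result is as follows.

\begin{thm}\label{thm_main}
Let $(p,q)$ satisfy \eqref{eq_range} and $q_*>q_0$. Then \eqref{eq_main} holds with margin $\kappa(q_*)\Lambda$.
\end{thm}

The case $q_*\ge q_c$ is a routine combination of \cite{BDK} and \cite{SY}; the new range is $q_*<q_c$. The coefficient $\kappa(q_*)$ cannot be lowered, even without damping.

\begin{thm}\label{thm_sharp}
For each $\varepsilon>0$ there is a smooth metric on the torus $\mathbb T^n$, with $\Lambda>0$, which has the following property. Let $a=0$, let $(p,q)$ satisfy \eqref{eq_range}, and let $\beta>0$. If \eqref{eq_main} holds for $\tau=\lambda+i\beta$ and all large $\lambda$, then $\beta\ge(1-\varepsilon)\kappa(q_*)\Lambda$.
\end{thm}

Within \eqref{eq_range}, the conclusion of Theorem \ref{thm_BDK} therefore holds on all manifolds if and only if $q_*\ge q_c$. The range of Shao and Yao is sharp, and the question in \cite{BHSS} has a negative answer. By rescaling the metric, the failure can be placed on any given line $\Im\tau=\beta>0$.

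To discuss the remaining exponents, let $Eu(x)=\int_{S^{n-1}}e^{ix\cdot\theta}u(\theta)\,d\theta$. The restriction conjecture for the sphere is the assertion
\begin{equation}\label{eq_R}
\|Eu\|_{L^q(\R^n)}\le C_q\|u\|_{L^q(S^{n-1})}\quad\text{for all }q>\frac{2n}{n-1}.
\end{equation}

\begin{thm}\label{thm_equiv}
For each $n\ge3$ the following statements are equivalent.
\begin{itemize}
\item[(i)] The restriction conjecture \eqref{eq_R} holds.
\item[(ii)] There is a constant $b_n$ such that \eqref{eq_main} holds with margin $b_n\Lambda$, for all $(M,g)$, all $a$, and all $(p,q)$ satisfying \eqref{eq_range}.
\item[(iii)] For $a=0$, each $(M,g)$, and each pair \eqref{eq_range} on the Sobolev line, there is $\beta>0$ such that \eqref{eq_main} holds for $\tau=\lambda+i\beta$ and all large $\lambda$.
\end{itemize}
\end{thm}

For $n=3$, \eqref{eq_R} is contained in Theorem 1.1 of the recent preprint \cite{OAI}. We use that preprint only for the following consequence.

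\begin{cor}
If $n=3$, then \eqref{eq_main} holds with margin $b_3\Lambda$ in the whole range \eqref{eq_range}. In particular, it holds with margin $0$ when $\Lambda=0$.
\end{cor}

On the Sobolev line in dimension three, the range of \cite{SY} is $4\le q\le12$, that of Theorem \ref{thm_main} is $10/3<q<30$, and that of the corollary is $3<q<\infty$.

\begin{rem}
We expect the margin $\kappa(q_*)\Lambda$ to suffice in all of \eqref{eq_range}, but we do not prove this for $q_*\le q_0$. By Theorem \ref{thm_equiv} it would imply \eqref{eq_R}, and assuming \eqref{eq_R} our argument gives only the larger margin $b_n\Lambda$. Also, Theorem \ref{thm_sharp} concerns the class of all manifolds; a particular manifold may allow a smaller margin.
\end{rem}

Let us describe the proofs. As in \cite{BDK}, we first average the damping by the conjugation of \cite{Sj}. As in \cite{BSSY,SY}, we then write the resolvent as a time integral and separate short from long times. Up to time $t$, the flow can focus the wave emitted by a point by a factor at most about $e^{\Lambda t}$ in each direction. This bounds its mass in phase space balls, that is, a microlocal Kakeya--Nikodym norm in the sense of Blair and Sogge \cite{BS}. Gao, Wu and Xi \cite{GWX} estimate $L^q$ norms in terms of such norms, with an arbitrarily small power loss. We deduce the form that we need from their linear estimate, by a quantum version of Marstrand's projection theorem for Lagrangian planes, cf.\ \cite{BFMT}. The loss is removed with the sparse coverings of Tao \cite{Tao}. Below $q_0$ the ball condition is not enough, and we also use that the wave is Lagrangian. Its sheets are counted by polynomial approximation, following an idea of Yomdin \cite{Yom}. The examples are metrics with self-focal points, built in the manner of \cite{Besse}.

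Section \ref{sec_prelim} contains the tools from semiclassical and harmonic analysis. In Section \ref{sec_red} we reduce \eqref{eq_main} to a long time estimate. Theorem \ref{thm_main} is proved in Section \ref{sec_main}, and the implication (i)$\Rightarrow$(ii) of Theorem \ref{thm_equiv} in Section \ref{sec_suff}. Since (ii)$\Rightarrow$(iii) is trivial, it remains to prove Theorem \ref{thm_sharp} and (iii)$\Rightarrow$(i), which we do in Section \ref{sec_examples}.

\section{Preliminaries on semiclassical analysis and oscillatory integrals}\label{sec_prelim}

Throughout, $d=n-1$ and $0<h\ll1$. We use the semiclassical calculus of \cite{Zw}. For functions on $M$ or $\R^n$, the symbols $\|\cdot\|_p$ and $\|\cdot\|_{p,Y}$ denote $L^p$ and $L^p(Y)$ norms \emph{for the measure} $h^{-n}dx$. The usual norms are written $\|\cdot\|_{L^p}$.

With this normalization, operators in $\Psi^0$ are bounded on $L^p$ for $1<p<\infty$. Operators in $\Psi^{-2}$ are bounded from $L^p$ to $L^q$ if $1<p\le q<\infty$ and $\frac1p-\frac1q\le\frac2n$. A compactly microlocalized pseudodifferential operator $X$ has kernel $\cO(\langle\dist(x,y)/h\rangle^{-\infty})$, so $\|X\|_{p\to q}\lesssim1$ whenever $p\le q$. All these bounds are uniform in $h$.

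Put $Q_0=\frac12(-h^2\Delta_g-1)$. Summing Sogge's spectral cluster estimates \cite[Chapter 5]{So} by the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_sogge}
\|Xu\|_{q_c}\lesssim h^{1/2}\big(l^{-1/2}\|u\|_2+l^{1/2}h^{-1}\|Q_0u\|_2\big),\qquad h\le l\lesssim1.
\end{equation}

\subsection{Wave packets}
For $z=(\xi_0,\zeta)\in T^*\R^d$ let $\varphi_z(\xi)=(\pi h)^{-d/4}e^{i\zeta\cdot(\xi-\xi_0)/h-|\xi-\xi_0|^2/2h}$. The transform $Wv(z)=(2\pi h)^{-d/2}\langle v,\varphi_z\rangle$ is an isometry of $L^2(\R^d)$ into $L^2(\R^{2d})$. Let $\mu_v=|Wv|^2dz$. The formula $Wv=WW^*Wv$ gives
\begin{equation}\label{eq_point}
|Wv(z)|^2\lesssim h^{-d}\int e^{-|z-z'|^2/4h}\,d\mu_v(z').
\end{equation}
On $M$ we define $W$ and $\mu_u$ in the same way, using a finite atlas and a quadratic partition of unity.

Fix a small $\eta>0$, put $w=h^{1/2-\eta}$, and write $\Omega^\varrho$ for the $\varrho$-neighborhood of a set $\Omega$. A family $u=u(h)$, bounded in $L^2$, is \emph{carried by} $\Omega=\Omega(h)$ if the complement of $\Omega$ has $\mu_u$-measure $\cO(h^\infty)$. Non-stationary phase gives two standard facts. First, $W^*c$ is carried by $(\supp c)^w$ if $\|c\|_{L^2}\lesssim1$. Second, if $u$ is carried by $\Omega$, and $A$ is an $L^2$-bounded compactly microlocalized Fourier integral operator with canonical relation $\mathcal C$, then $Au$ is carried by $(\mathcal C(\Omega^w))^w$. The remainders are uniform in $u$ and $\Omega$, and for $A$ in a bounded family.

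For $G\in\mathrm U(d)\subset\mathrm{Sp}(2d,\R)$, let $\mathcal M_G$ be the associated semiclassical metaplectic operator, which is defined up to a sign.

\begin{lem}\label{lem_proj}
Let $v\in\mathcal S(\R^d)$. Assume that $\|v\|_{L^2}^2\le F$, and that $\mu_v(D)\le F\varrho^d$ for every ball $D$ of radius $\varrho\ge h^{1/2}$. Then
\[
\int_{\mathrm U(d)}\|\mathcal M_Gv\|_{L^4}^4\,dG\lesssim F\|v\|_{L^2}^2\log(1/h).
\]
\end{lem}

\begin{proof}
Let $\mathcal T_Z$, $Z\in\R^{2d}$, be the Weyl translations, and let $\mathcal A(Z)=|\langle\mathcal T_Zv,v\rangle|^2$. By Plancherel's theorem, $\|v\|_{L^4}^4=(2\pi h)^{-d}\int\mathcal A(0,\zeta)\,d\zeta$. Replacing $v$ by $\mathcal M_Gv$ replaces $\mathcal A$ by $\mathcal A\circ G^{-1}$. Since $\mathrm U(d)$ is transitive on spheres, the integral to be estimated equals
\[
c\,h^{-d}\int\mathcal A(Z)|Z|^{-d}dZ=c'h^{-3d/2}\int_0^\infty I(s)s^{d/2}\frac{ds}s,\qquad I(s)=\int\mathcal A(Z)e^{-s|Z|^2/2h}dZ.
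\]
Moyal's identity, applied to $v$ and $\mathcal T_{Z'}v$, gives the well-known fact that $\mathcal A$ is its own semiclassical symplectic Fourier transform. Hence $I(s)=s^{-d}I(1/s)$, and it suffices to integrate over $s\ge1$.

The squared modulus of the symplectic Fourier transform of $\mu_v$, taken without normalizing factor, is $\mathcal A(Z)e^{-|Z|^2/2h}$. For $s\ge2$ this gives
\begin{align*}
I(s)&=\Big(\frac{2\pi h}{s-1}\Big)^d\iint e^{-\frac{|z-z'|^2}{2h(s-1)}}d\mu_v(z)\,d\mu_v(z')\\
&\lesssim (h/s)^dF\|v\|_{L^2}^2\min\big((hs)^{d/2},1\big).
\end{align*}
For $1\le s\le2$, \eqref{eq_point} gives $I(s)\le I(1)=(2\pi h)^{2d}\int|Wv|^4\lesssim h^{3d/2}F\|v\|_{L^2}^2$. Integration in $s$ finishes the proof.
\end{proof}

\subsection{Oscillatory integrals}
Consider an operator
\begin{equation}\label{eq_H}
\cH v(x)=\int_{\R^d}e^{i\phi(x,\xi)/h}\alpha(x,\xi)v(\xi)\,d\xi,\qquad x\in\R^n,
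\end{equation}
where $\alpha$ is smooth and has small support. The phase is called \emph{positive definite} if each map $\xi\mapsto\p_x\phi(x,\xi)$ parametrizes a hypersurface with definite second fundamental form. We use the following theorem, which builds on \cite{Lee,GHI}.

\begin{thm}[{\cite[Theorem 1.3]{GWX}}]\label{thm_GWX}
Let $\phi$ be positive definite, $q\ge q_0$, and $\frac1r=1-\frac{n+1}{dq}$. Then $\|\cH v\|_q\le C_\eta h^{-\eta}\|v\|_{L^r}$ for every $\eta>0$.
\end{thm}

By expanding in Fourier series, one may allow $\alpha$ to depend on $h$, boundedly in $C^\infty$.

Let $\mathcal E_{r,q}(R)$ be the norm of $E:L^r(S^{d})\to L^q(B(0,R))$.

\begin{lem}\label{lem_freeze}
Assume that $\xi\mapsto\p_x\phi(x,\xi)$ parametrizes an open part of $S^*_xM$. If $v$ is supported in a ball of radius $\theta\lesssim1$, and $B$ is a ball of radius $l$, then
\[
\|\cH v\|_{q,B}\lesssim(1+l^2\theta^2/h)^n\,\mathcal E_{r,q}(Cl/h)\,\|v\|_{L^r}.
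\]
\end{lem}

\begin{proof}
Let $\xi_0$ and $x_0$ be the centers of the two balls. Choose coordinates $x=(s,x')$ with $x'=\p_\xi\phi(x,\xi_0)$. Then
\[
\phi(x,\xi)-\phi(x,\xi_0)=x'\cdot(\xi-\xi_0)+\cO(|\xi-\xi_0|^2).
\]
Taylor expansion in $x$ shows that, up to a function of $x$ and a function of $\xi$, the phase equals $(x-x_0)\cdot\p_x\phi(x_0,\xi)+\mathcal R(x,\xi)$, where $|(\theta\p_\xi)^\gamma\mathcal R|\le C_\gamma l^2\theta^2$. Expand $\alpha e^{i\mathcal R/h}$ in a Fourier series in $(\xi-\xi_0)/\theta$. The coefficients are $\cO((1+l^2\theta^2/h)^n\langle k\rangle^{-n})$, $k\in\mathbb Z^d$, uniformly for $x\in B$. After a linear change of variables, each term is the operator $E$ evaluated at $(x-x_0)/h$.
\end{proof}

\subsection{Two covering lemmas}
The first lemma is a form of \cite[Lemma 3.3]{Tao}.

\begin{lem}\label{lem_sparse}
Given $k,C_1\ge1$, with $k$ an integer, there is $C$ with the following property. Any union of $N$ unit lattice cubes in $\R^n$ is covered by at most $CN^{1/k}$ families of balls. Each family consists of at most $N$ balls, with a common radius $R\le CN^C$ and with $(C_1RN)^4$-separated centers.
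\end{lem}

\begin{proof}
Let $R_0=n$ and $R_{j+1}=2(3C_1NR_j)^4$. Assign to the center $x$ of each cube the first $j<k$ for which $B(x,R_{j+1})$ contains at most $N^{(j+1)/k}$ centers. Then $B(x,R_j)$ contains at least $N^{j/k}$ centers. In the class $j$, take a maximal $2R_j$-separated subset. The balls of radius $3R_j$ about its points cover the cubes of that class. Each of its points has at most $N^{1/k}$ others within distance $R_{j+1}/2$. A greedy coloring gives the families.
\end{proof}

\begin{lem}\label{lem_alg}
Let $G$ be a polynomial map of degree at most $N$ from a ball of $\R^d$ to $\R^d$. The set where $|G|\le\varrho$ and $\|(dG)^{-1}\|\le\varsigma$ is a union of at most $C_N$ sets of diameter at most $C_N\varrho\varsigma$.
\end{lem}

\begin{proof}
The set is semialgebraic of bounded complexity. It therefore has boundedly many connected components, and two points of a component are joined in it by a semialgebraic path $\gamma$ of bounded complexity, see \cite[Chapter 4]{YC}. Each coordinate of $G\circ\gamma$ has boundedly many intervals of monotonicity. So $G\circ\gamma$ has length at most $C_N\varrho$, and $\gamma$ has length at most $C_N\varrho\varsigma$.
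\end{proof}

\section{Damped wave equation. Reduction to a long time estimate}\label{sec_red}

Since $P(\tau)$ is its own transpose, \eqref{eq_main} holds for $(p,q)$ if and only if it holds for $(q',p')$. We may therefore assume that $q_*=q\le p'$. Notice that \eqref{eq_range} gives
\begin{equation}\label{eq_sum}
\frac1{p'}+\frac1q<\frac2{q_c},\qquad\text{and hence }p'>q_c.
\end{equation}
Suppose that we wish to prove \eqref{eq_main} with margin $b\Lambda$, where $b\ge0$.

\subsection{Easy spectral regions}
On compact sets without eigenvalues, \eqref{eq_main} follows from elliptic regularity and the Sobolev embedding. By the symmetries $\tau\mapsto-\bar\tau$ and $(a,\tau)\mapsto(-a,-\tau)$, it remains to consider $\Re\tau\ge0$ and $\Im\tau\ge A_++\delta$.

Let $\beta_1=2\sup|a|+1+\delta$. Taking the imaginary part of $\bar\tau\langle P(\tau)u,u\rangle$ shows that $\|P(\tau)^{-1}\|_{L^2\to L^2}\le1$ for $\Im\tau\ge\beta_1$. For smooth $f_1,f_2$, the function $\tau^{2-n(1/p-1/q)}\langle P(\tau)^{-1}f_1,f_2\rangle$ is thus holomorphic and of polynomial growth in this half-plane. By the Phragm\'en--Lindel\"of principle, \eqref{eq_main} holds there if it holds on the boundary. We are left with
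\[
\tau=h^{-1}+i\beta,\qquad\beta\text{ in a compact subset of }(A_++b\Lambda,\infty),
\]
and there \eqref{eq_main} is the statement $\|(h^2P(\tau))^{-1}\|_{p\to q}\lesssim1$.

\subsection{Analysis in the crucial spectral region}
Fix a small $\varepsilon>0$. By \cite[Section 2]{Sj}, see also \cite[Section 5.1]{BDK}, the operator $\frac12h^2P(\tau)$ is conjugate, by an invertible elliptic element of $\Psi^0$, to $Q_0+ih(\mathcal B_0-\beta)$. Here $\mathcal B_0\in\Psi^0$ has a real principal symbol, which is at most $A_++\varepsilon/2$ near $S^*M$. Subtracting from $\mathcal B_0$ an operator microsupported away from $S^*M$, and using the sharp G{\aa}rding inequality, we get $\mathcal B\in\Psi^0$ with $\Re\mathcal B\le A_++\varepsilon$. Put
\[
\cQ=Q_0+ih(\mathcal B-\beta),\qquad\Gamma=\beta-A_+-\varepsilon>0,\qquad U(t)=e^{\Gamma t}e^{-it\cQ/h}.
\]
Then $U(t)$ is a contraction on $L^2$ for $t\ge0$, and
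\[
\cQ^{-1}=\frac ih\int_0^\infty e^{-\Gamma t}U(t)\,dt=\cO(h^{-1}):L^2\to L^2.
\]
Since $\cQ$ is elliptic off $S^*M$, composing $\cQ^{-1}$ on either side with an element of $\Psi^0$ microsupported off $S^*M$ gives an element of $\Psi^{-2}$, modulo $\cO(h^\infty)$ smoothing operators. In particular, $(Q_0+ih(\mathcal B_0-\beta))\cQ^{-1}=I+\cO(h)$ on $L^p$, so it suffices to bound $\cQ^{-1}$. For the same reason it suffices to bound $X\cQ^{-1}X$, where $X$ is microsupported near $S^*M$ and equal to $I$ microlocally near it.

Take $t_0>0$ much smaller than the injectivity radius. Choose $\rho_1,\rho_2\in C_0^\infty((t_0,2t_0))$ with $\sum_{j\in\mathbb Z}\rho_1(t-t_j)=1$, where $t_j=jt_0/2$, and $\int\rho_2=1$. For $t\ge0$, the function $\rho_0(t)=1-\sum_{j\ge0}(\rho_1*\rho_2)(t-t_j)$ is supported in $[0,4t_0]$. With $\tilde S_i=\int_0^\infty\rho_i(t)e^{-\Gamma t}U(t)\,dt$, $S_1=X\tilde S_1$ and $S_2=\tilde S_2X$, we obtain
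\begin{equation}\label{eq_split}
X\cQ^{-1}X=\frac ihX\tilde S_0X+i\sum_{j\ge0}e^{-\Gamma t_j}T_{t_j},\qquad T_t=h^{-1}S_1U(t)S_2.
\end{equation}

\subsection{Short times}
The first term in \eqref{eq_split} is handled as in \cite{SY}. Decompose it as $\sum_{j\ge0}R_j$, where $R_j$ comes from the times $t\sim l=2^jh$, and $R_0$ from $t\lesssim h$. For $t\ge h$ the kernel of $XU(t)X$ with respect to $dy$ is
\[
(ht)^{-n/2}e^{\frac ih(\frac{\dist(x,y)^2}{2t}+\frac t2)}\alpha(t,x,y;h)+\cO(h^\infty),
\]
where $\alpha$ and its $t\p_t$-derivatives are bounded. Stationary phase in $t$ gives $\|R_j\|_{1\to\infty}\lesssim2^{-jd/2}$. The time integral defining $R_j$ is $\cO(l)$ on $L^2$. An integration by parts in $t$ shows that its composition with $Q_0$ is $\cO(h)$. So \eqref{eq_sogge} and its dual give
\[
\|R_j\|_{2\to q_c}+\|R_j\|_{q_c'\to2}\lesssim2^{j/2}.
\]
By interpolation,
\[
\|R_j\|_{p\to q}\lesssim2^{j(\frac{n+1}2(\frac1{p'}+\frac1q)-\frac d2)}\qquad\text{if }\frac1{p'}\ge\frac2{qq_c},
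\]
and this is summable by \eqref{eq_sum}. If $\frac1{p'}<\frac2{qq_c}$, we use the factor $X$ to pass to the case of equality. The bound is then $2^{j(n/q-d/2)}$, which is summable since $q>2n/d$.

\subsection{Long times}
Set $K=K(t)=e^{(\Lambda+\varepsilon)t}$. Since $\varepsilon$ is arbitrary, \eqref{eq_split} shows that margin $b\Lambda$ will follow from
\begin{equation}\label{eq_goal}
\|T_t\|_{p\to q}\le C_\varepsilon K^{b+\varepsilon},\qquad t\ge0.
\end{equation}
The bounds above with $l\sim1$ give $\|S_2\|_{p\to2}\lesssim h^{1/2}$ for $p'\ge q_c$, and $\|S_1\|_{2\to q}\lesssim h^{1/2}$ for $q\ge q_c$. Interpolating the latter with $\|S_1\|_{2\to2}\lesssim1$, we find
\begin{equation}\label{eq_triv}
\|T_t\|_{p\to q}\lesssim h^{-\kappa(q)/2},\qquad p'\ge q_c,\quad q\ge2.
\end{equation}
This proves \eqref{eq_goal} for $b\ge\kappa(q)$, provided that $q\ge q_c$ or $K\ge h^{-1/2}$. From now on we assume that $K\le h^{-1/2}$, so that $t=\cO(\log(1/h))$.

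By stationary phase in $t$, the kernel of $S_i$ is $h^{-d/2}e^{i\dist(x,y)/h}\alpha_i(x,y;h)$ modulo $\cO(h^\infty)$, where $\alpha_i$ is supported in $t_0\le\dist(x,y)\le2t_0$. We factor $S_1$ by Huygens' principle. Localize $(x,y)$ near a point $(x_0,y_0)$. Let $\xi\in\R^d$ be a coordinate on a small hypersurface orthogonal to the geodesic from $y_0$ to $x_0$ at its midpoint. The function $\xi\mapsto\dist(x,\xi)+\dist(\xi,y)$ has a nondegenerate minimum, equal to $\dist(x,y)$. For a suitable cutoff $\chi$ we thus have
\[
h^{-d}\int e^{i(\dist(x,\xi)+\dist(\xi,y))/h}\chi(\xi)^2\,d\xi=h^{-d/2}e^{i\dist(x,y)/h}e(x,y;h),
\]
with an elliptic symbol $e$. Expand $\alpha_1/e$ in a Fourier series in $x$. It follows that $S_1$ is an absolutely convergent combination of operators $h^{-d/2}e^{ik\cdot x}\cH J$. Here $\cH$ is one of finitely many fixed operators \eqref{eq_H} with $\phi(x,\xi)=\dist(x,\xi)$, and $J$ has the kernel
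\[
h^{-d/2}e^{i\dist(\xi,y)/h}\chi(\xi)\tilde\alpha(y),
\]
with $\tilde\alpha$ in a bounded subset of $C_0^\infty$. The operator $J:L^2(M)\to L^2(\R^d)$ is bounded, by H\"ormander's $L^2$ estimate \cite[Chapter 2]{So}. Its canonical relation is part of the graph of a map $\pi$ from a flow box in $S^*M$ to $T^*\R^d$. This map sends a covector to the point where its geodesic crosses the hypersurface, together with the tangential momentum there.

Up to $\cO(h^\infty)$, the function $T_tf$ is therefore a combination of functions $e^{ik\cdot x}\cH v$, where
\begin{equation}\label{eq_v}
v=h^{-1-d/2}JU(t)S_2f=\int_Mf(y)\,v_y\,h^{-n}dy,\qquad v_y=JU(t)\psi_y,
\end{equation}
and $\psi_y=e^{i\dist(\cdot,y)/h}\alpha_2(\cdot,y;h)$. The two formulas for $v$ give
\begin{equation}\label{eq_vL2}
\|v\|_{L^2}\lesssim\min\big(\|f\|_{q_c'},\|f\|_1\big).
\end{equation}

\begin{lem}\label{lem_prop}
\emph{(i)} If $D\subset T^*\R^d$ is a ball of radius $\varrho\ge w$, then $\mu_{v_y}(D)\lesssim(K\varrho)^d$. Consequently $\mu_v(D)\lesssim(K\varrho)^d\|f\|_1^2$.

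\emph{(ii)} Let $K\le h^{-1/4}$ and $\eta<1/8$. Then $v_y$ is carried by $z_y(\Omega_y)^{CKw}$, where $\Omega_y\subset S^*_yM$ is compact and $z_y$ is a Lagrangian immersion of $\Omega_y^{c/K}$ into $T^*\R^d$. Moreover,
\[
|\p^\gamma z_y|\le C_\gamma K^{|\gamma|},\qquad|dz_y\cdot e|\ge c|e|/K.
\]
\end{lem}

\begin{proof}
Extend $\Phi_t$ to $T^*M$ as the flow of $|\xi|^2/2$. Choose $T_1$, and then a thin invariant shell around $S^*M$, so that $\Phi_{\pm T_1}$ has Lipschitz constant at most $e^{(\Lambda+\varepsilon)T_1}$ for the path metric of the shell. Write $U(t)$ as a product of $\cO(\log(1/h))$ contractions $U(t')$, with $t'=T_1$ for all but one of them. Near $S^*M$ each factor is a Fourier integral operator. It moves a carrying set by the flow and enlarges it by $\cO(w)$. The energy changes by $\cO(w\log(1/h))$ in total, so we remain in the shell. Summing a geometric series, we obtain the following. If $u$ is carried by $\Omega\subset(S^*M)^{Cw}$, then $U(t)u$ is carried by $(\Phi_t\Omega)^{CKw}$ and $U(t)^*u$ by $(\Phi_{-t}\Omega)^{CKw}$.

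(i) Let $c$ be supported in $D$, with $\|c\|_{L^2}=1$. Then $J^*W^*c$ is carried by the points of $(S^*M)^{Cw}$ within $C\varrho$ of an orbit segment of bounded length. Hence $u=U(t)^*J^*W^*c$ is $\cO(h^\infty)$ in $L^2$ outside the $CK\varrho$-neighborhood of a geodesic segment of bounded length. This neighborhood has volume $\cO((K\varrho)^d)$, and $\psi_y$ is bounded. Therefore
\[
|\langle Wv_y,c\rangle|=|\langle\psi_y,u\rangle|\lesssim(K\varrho)^{d/2}.
\]
The bound for $\mu_v$ follows from Minkowski's inequality.

(ii) The function $\psi_y$ is carried by the $w$-neighborhood of the set of points $\Phi_s(y,\omega)$ with $\omega\in S^*_yM$ and $t_0\le s\le2t_0$. So we may take $z_y(\omega)=\pi(\Phi_t(y,\omega))$, where $\Omega_y$ is the set of $\omega$ for which $\Phi_t(y,\omega)$ lies in a suitable compact part of the flow box. The Jacobi fields that vanish at $y$ and are normal to the geodesic form a Lagrangian subspace of the contact hyperplane. On that hyperplane $d\pi$ is a symplectic isomorphism. This, and the Lipschitz bound for $\Phi_{-t}$, give the Lagrangian property and the lower bound. The bounds on higher derivatives of the flow are standard, see \cite[Appendix C]{DyG}.
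\end{proof}

\subsection{Removal of small power losses}
For $r\ge2$ put $\cN_r(f)=\|f\|_{q_c'}^{2/r}\|f\|_1^{1-2/r}$. Then $\|v\|_{L^2}\lesssim\cN_r(f)$ by \eqref{eq_vL2}. Terms of size $\cO(h^\infty)\|f\|_1$ are $\cO(h^\infty)\cN_r(f)$, and we shall omit them.

\begin{prop}\label{prop_removal}
Let $2\le r\le q_1$ and $b\ge\frac d2(1-\frac2r)$. Suppose that for every $\eta>0$, and all $K\le h^{-1/2}$,
\begin{equation}\label{eq_hyp}
\mathcal E_{r,q_1}(R)\le C_\eta R^\eta,\qquad\|\cH v\|_{q_1}\le C_\eta h^{-\eta}K^b\cN_r(f).
\end{equation}
Then $\|T_t\|_{p\to q}\lesssim K^b$ for $K\le h^{-1/2}$, whenever $q>q_1$ and $\frac1{p'}<\frac2{rq_c}$.
\end{prop}

\begin{proof}
We claim that for each $k$, and each union $Y$ of $N$ cubes of side $h$,
\begin{equation}\label{eq_sets}
\|\cH v\|_{q_1,Y}\le C_kN^{2/k}K^b\cN_r(f).
\end{equation}
If $N\ge h^{-c}$, with any fixed $c=c(k)>0$, this follows from \eqref{eq_hyp}. Otherwise, apply Lemma \ref{lem_sparse} at scale $h$, with $C_1$ large. Consider one family of balls $B$, with centers $x_B$ and radius $Rh$, and put $R'=C_1RN$. If $c$ is small, then $R'\le h^{-1/4}$.

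Let $\chi_1\in C_0^\infty(\R^d)$ equal $1$ on the unit ball, and let $\chi_2(\xi)$ be a cutoff equal to $1$ on the support of the amplitude of $\cH$. Define
\[
A_B=\chi_1(D_\xi/R')\,e^{i\phi(x_B,\xi)/h}\chi_2(\xi),\qquad v_B=e^{-i\phi(x_B,\xi)/h}A_Bv.
\]
For $x\in B$, the function $\alpha(x,\xi)e^{i(\phi(x,\xi)-\phi(x_B,\xi))/h}$ has $\xi$-derivatives of order $j$ bounded by $C_jR^j$. Hence $\cH v=\cH v_B+\cO(R'^{-\infty})\|v\|_{L^2}$ on $B$. The remainder has norm $\cO(\|v\|_{L^2})$ in $L^{q_1}$ of the union of the balls.

We next estimate $v_B$. For $B\ne B'$, the kernel of $A_BA_{B'}^*$ on the Fourier side is supported in $|\zeta|,|\zeta'|\lesssim R'$. There it equals a bounded factor times
\[
\int\chi_2(\xi)^2e^{i(\phi(x_B,\xi)-\phi(x_{B'},\xi))/h+i(\zeta'-\zeta)\cdot\xi}d\xi=\cO\big((|x_B-x_{B'}|/h)^{-d/2}\big).
\]
The last bound is the usual stationary phase estimate for a positive definite phase. Since $|x_B-x_{B'}|\ge R'^4h$, we get $\|A_BA_{B'}^*\|\lesssim R'^{-d}\le N^{-1}$. Schur's test gives
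\[
\sum_B\|A_Bv\|_{L^2}^2\lesssim\|v\|_{L^2}^2.
\]
Further, $A_Bv(\xi_0)$ is the pairing of $v$ with $R'^d\check\chi_1(R'(\xi_0-\xi))e^{i\phi(x_B,\xi)/h}\chi_2(\xi)$. Decompose this function dyadically in $R'|\xi-\xi_0|$. The $j$th piece has $L^2$ norm $\cO(2^{-jn}R'^{d/2})$. In the pairing it is carried by a ball of radius $C2^j/R'$. Lemma \ref{lem_prop}(i) therefore gives
\[
\|A_Bv\|_{L^\infty}\lesssim K^{d/2}\|f\|_1.
\]
Apply Lemma \ref{lem_freeze} with $\theta\sim1$ and $l=Rh\le h^{1/2}$. Since $q_1\ge r\ge2$, we obtain
\begin{align*}
\Big(\sum_B\|\cH v_B\|_{q_1,B}^{q_1}\Big)^{1/q_1}&\le C_\eta R^\eta\Big(\sum_B\|A_Bv\|_{L^r}^r\Big)^{1/r}\\
&\le C_\eta R^\eta\|v\|_{L^2}^{2/r}\big(K^{d/2}\|f\|_1\big)^{1-2/r}.
\end{align*}
Choose $\eta$ so that $R^\eta\lesssim N^{1/k}$ and sum over the families. This proves \eqref{eq_sets}.

The bound \eqref{eq_sets} passes to $T_tf$. It shows that the $N$th largest of the norms of $T_tf$ in $L^{q_1}$ of an $h$-cube is $\cO(N^{2/k-1/q_1}K^b\cN_r(f))$. For $k$ large, these norms are $q$-summable. Now $T_t=X'T_tX'+\cO(h^\infty)$ for a compactly microlocalized $X'$, and the kernel bound for $X'$ gives $\|T_tf\|_q\lesssim K^b\cN_r(f)$.

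Finally, let $\|f\|_p=1$. Then $X'f$ is bounded. The part $f_j$ of $X'f$ where $|X'f|\sim2^{-j}$ has support of normalized measure $\cO(2^{jp})$. Thus $\cN_r(f_j)\lesssim2^{-j}2^{jp(1-2/(rq_c))}$, which is summable because $\frac1{p'}<\frac2{rq_c}$.
\end{proof}

\section{Damped wave equation. Proof of Theorem \ref{thm_main}}\label{sec_main}

By \eqref{eq_triv}, it remains to prove \eqref{eq_goal} with $b=\kappa(q)$ when $q_0<q<q_c$ and $K\le h^{-1/2}$. Choose $q_1\in(q_0,q)$ and define $r$ by $\frac1r=1-\frac{n+1}{dq_1}$. Then $2<r\le\min(q_1,4)$, and
\[
\frac d2\Big(1-\frac2r\Big)=\kappa(q_1),\qquad\frac2{rq_c}=\frac2{q_c}-\frac1{q_1}.
\]
By \eqref{eq_sum}, we may take $q_1$ so close to $q$ that $\frac1{p'}<\frac2{rq_c}$ and $\kappa(q_1)\le\kappa(q)+\varepsilon$. It then suffices to check \eqref{eq_hyp} with $b=\kappa(q_1)$. The first condition is Theorem \ref{thm_GWX} for the sphere.

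For the second, fix $\eta>0$. Let $G\in\mathrm U(d)$ be near the identity. By stationary phase, $\cH\mathcal M_G^{-1}$ is again of the form \eqref{eq_H}, up to a negligible operator, with a phase close to $\phi$ in $C^\infty$. This phase is positive definite. Theorem \ref{thm_GWX} gives
\[
C(G):=\sup_h\,h^\eta\|\cH\mathcal M_G^{-1}\|_{L^r\to q_1}<\infty.
\]
The function $C(G)$ is measurable, so it is bounded on some set $\mathcal G\subset\mathrm U(d)$ of positive measure. This set is independent of $h$, $t$ and $f$.

By Lemma \ref{lem_prop}(i) and \eqref{eq_vL2}, the hypotheses of Lemma \ref{lem_proj} hold with $F=Ch^{-d\eta}K^d\|f\|_1^2$. Hence there is $G\in\mathcal G$ with
\[
\|\mathcal M_Gv\|_{L^4}^4\lesssim F\|v\|_{L^2}^2\log(1/h).
\]
Since $\mathcal M_G$ is unitary and $2<r\le4$, H\"older's inequality and \eqref{eq_vL2} give
\begin{align*}
\|\cH v\|_{q_1}\lesssim h^{-\eta}\|\mathcal M_Gv\|_{L^r}&\lesssim h^{-\eta}\|v\|_{L^2}^{2/r}\big(F\log(1/h)\big)^{\frac12-\frac1r}\\
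&\lesssim h^{-C\eta}K^{\kappa(q_1)}\cN_r(f).
\end{align*}
As $\eta$ is arbitrary, this is the second condition in \eqref{eq_hyp}. Theorem \ref{thm_main} is proved.

\section{Damped wave equation. Proof of Theorem \ref{thm_equiv}, sufficiency}\label{sec_suff}

In this section we assume \eqref{eq_R}.

\begin{prop}\label{prop_lag}
There is $b_n\ge n$, depending only on $n$, such that for $2n/d<q\le q_c$ and every $\eta>0$ we have $\|\cH v\|_q\le C_\eta h^{-\eta}K^{b_n}\cN_q(f)$.
\end{prop}

\begin{proof}
If $K\ge h^{-1/4}$, the trivial bound $\|\cH v\|_q\lesssim h^{-n/q}\|v\|_{L^2}$ suffices. Let $K\le h^{-1/4}$ and $\eta<1/8$, and let $w_1=CKw$ be the radius in Lemma \ref{lem_prop}(ii). We write $A\lessapprox B$ for $A\le C_\eta(Kh^{-\eta})^{C}B$, where the exponent $C$ depends only on $n$. We must show that $\|\cH v\|_q\lessapprox\cN_q(f)$.

\emph{Step 1: a majorant.} Let $\nu=|f(y)|h^{-n}dy$, a measure of mass $\|f\|_1$, and let
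\[
m(z)=\nu\{y:\dist(z,z_y(\Omega_y))\le w_1\}.
\]
By \eqref{eq_point} and Lemma \ref{lem_prop}(i), $|Wv_y|\lessapprox h^{-d/4}$. Restrict each $Wv_y$ to $z_y(\Omega_y)^{w_1}$ and integrate in $y$. Up to negligible terms this gives
\begin{equation}\label{eq_c}
v=W^*c,\qquad\|c\|_{L^2}\lesssim\|f\|_{q_c'},\qquad|c(z)|\lessapprox h^{-d/4}m(z).
\end{equation}

\emph{Step 2: conjugate points.} Choose coordinates $x=(s,x')$ in which the ray labeled by $z=(\xi,\zeta)$ is a graph $x'=x'(s,z)$, $s\in I_0$, with $|I_0|\le1/2$. This ray is defined by $\zeta+\p_\xi\phi(s,x',\xi)=0$. Put
\[
H(s,z)=\p_\xi^2\phi(s,x'(s,z),\xi).
\]
Then $\p_sH$ is a second fundamental form of the cosphere, and so it is uniformly definite.

Call a dyadic interval $I\subset I_0$ \emph{good for} $(y,\omega)$ if
\begin{equation}\label{eq_good}
|\dot\zeta+H(s,z_y(\omega))\dot\xi|\ge|I|\,|(\dot\xi,\dot\zeta)|\quad\text{for all }s\in I,\ (\dot\xi,\dot\zeta)\in\operatorname{Ran}dz_y(\omega).
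\end{equation}
For each $(y,\omega)$, at most $C_0$ intervals of each length $l$ are not good. Indeed, suppose first that the Lagrangian plane in \eqref{eq_good} is a graph $\dot\zeta=-H_0\dot\xi$, with $H_0$ symmetric. The eigenvalues of $H(s,z_y(\omega))-H_0$ are monotone in $s$, with speed bounded below. They all exceed $Cl$ in modulus outside $d$ intervals of length $\cO(l)$. There the inequality in \eqref{eq_good} holds if $C$ is large, because $H$ is bounded. The general case follows since graphs are dense and failure of \eqref{eq_good} is an open condition.

Call $I$ \emph{good for} $(y,z)$ if it is good for some $(y,\omega)$ with $\omega\in\Omega_y$ and $|z_y(\omega)-z|\le w_1$. Call $I$ \emph{good for} $z$ if
\[
\nu\{y: I\text{ is good for }(y,z)\}\ge m(z)/2.
\]
By Chebyshev's inequality, at most $2C_0$ intervals of each length are not good for $z$.

Fix a dyadic length $l_0\sim C_2w_1$, with $C_2$ large. Let $\mathcal P(z)$ be the collection of maximal dyadic intervals among those that are good for $z$ and of length at least $l_0$, or have length $l_0$. This is a partition of $I_0$, with $\cO(1)$ intervals of each length. Let $c_I$ be the restriction of $c$ to $\{z:I\in\mathcal P(z)\}$. Then
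\begin{equation}\label{eq_cI}
\cH v=\sum_I1_I(s)\,\cH W^*c_I,\qquad\sum_{|I|=l}\|c_I\|_{L^2}^2\lesssim\|c\|_{L^2}^2.
\end{equation}
There are $\cO(\log(1/h))$ lengths $l$. By \eqref{eq_c} and \eqref{eq_cI}, it suffices to prove that
\begin{equation}\label{eq_I}
\|\cH W^*c_I\|_{q,I\times\R^d}^q\lessapprox\|c_I\|_{L^2}^2\|f\|_1^{q-2}.
\end{equation}

\emph{Step 3: tubes.} Fix $I$, with length $l$ and center $s_I$, and put $\theta=w_1/l$. Partition the $z$-space into cells $\sT$, on which $\xi$ ranges over a cube of side $\theta$ and $x'(s_I,z)$ over a cube of side $w_1$. Let
\[
v_\sT=W^*(1_\sT c_I),\qquad u_\sT=\cH v_\sT,\qquad m_\sT=\sup\{m(z):z\in\sT,\ I\in\mathcal P(z)\}.
\]
We discard the cells with $m_\sT=0$. The sections of $\sT$ with $\xi$ fixed have diameter $\cO(w_1)$. So \eqref{eq_c} gives $\|v_\sT\|_{L^\infty}\lessapprox m_\sT$. Also $v_\sT$ is negligible outside a ball of radius $C\theta$.

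For $s\in I$, the map $z\mapsto x'(s,z)-x'(s_I,z)$ has Lipschitz constant $\cO(l)$, and $l\theta=w_1$. Hence $u_\sT(s,\cdot)$ is negligible outside a ball $B_\sT(s)$ of radius $Cw_1$. Its semiclassical Fourier transform is negligible outside a ball $\hat B_\sT(s)$ of radius $C\theta$. The products $B_\sT(s)\times\hat B_\sT(s)$, and their fixed dilates, have bounded overlap. In $I\times\R^d$, the function $u_\sT$ lives in a ball of radius $Cl$, and $l^2\theta^2/h\lessapprox1$. Lemma \ref{lem_freeze} and \eqref{eq_R} therefore give
\begin{equation}\label{eq_tube}
\|u_\sT\|_{q,I\times\R^d}^q\lessapprox\|v_\sT\|_{L^q}^q\lessapprox\|1_\sT c_I\|_{L^2}^2\,m_\sT^{q-2}.
\end{equation}

\emph{Step 4: counting.} Fix $s\in I$ and a cube $Q\subset\R^d$ of side $w_1$. Let $\mathcal T(s,Q)$ be the set of cells for which $B_\sT(s)$ meets $Q$. We claim that
\begin{equation}\label{eq_count}
\sum_{\sT\in\mathcal T(s,Q)}m_\sT\lessapprox\|f\|_1.
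\end{equation}
Each $\xi$-cube of side $\theta$ occurs in $\cO(1)$ cells of $\mathcal T(s,Q)$. This proves \eqref{eq_count} if $l=l_0$, since then $\theta\sim1$.

Let $l>l_0$. In each cell choose $z_\sT$ with $I\in\mathcal P(z_\sT)$ and $m(z_\sT)\ge m_\sT/2$. Since $I$ is good for $z_\sT$,
\[
m_\sT\le4\nu\{y: I\text{ is good for }(y,z_\sT)\}.
\]
It suffices to show that, for fixed $y$, the number of cells $\sT\in\mathcal T(s,Q)$ with $I$ good for $(y,z_\sT)$ is $\lessapprox1$.

Fix $x=(s,x')$ with $x'\in Q$, write $z_y=(\xi_y,\zeta_y)$, and set
\[
G(\omega)=\zeta_y(\omega)+\p_\xi\phi(x,\xi_y(\omega)).
\]
Each cell being counted gives a point $\omega\in\Omega_y$ with $|z_y(\omega)-z_\sT|\le w_1$, at which \eqref{eq_good} holds. At this point $\p^2_\xi\phi(x,\xi_y)=H(s,z_y)+\cO(w_1)$. Since $l\ge C_2w_1$, Lemma \ref{lem_prop}(ii) gives
\begin{equation}\label{eq_G}
|G(\omega)|\le Cw_1,\qquad\|(dG(\omega))^{-1}\|\le CK/l.
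\end{equation}
Cover $\Omega_y$ by $\cO((Kh^{-\eta})^d)$ balls of radius $h^\eta/K$. On each of them, $G$ is within $h^2$ in $C^1$ of a Taylor polynomial whose degree depends only on $\eta$. By Lemma \ref{lem_alg}, the points satisfying \eqref{eq_G} lie in $\lessapprox1$ sets of diameter $\cO(K\theta)$. Their images under $\xi_y$ have diameter $\cO(K^2\theta)$, and so they come within $w_1$ of $\lessapprox1$ cubes of side $\theta$. This proves \eqref{eq_count}.

\emph{Step 5: summation.} The balls $\hat B_\sT(s)$, $\sT\in\mathcal T(s,Q)$, have bounded overlap. Interpolating between Plancherel's theorem and the triangle inequality in $L^\infty$, and then using H\"older's inequality, we get
\begin{align*}
\Big\|\sum_\sT u_\sT(s,\cdot)\Big\|_{L^q(Q)}^q&\lesssim\Big(\sum_{\mathcal T(s,Q)}\|u_\sT(s,\cdot)\|_{L^q}^{q'}\Big)^{q/q'}\\
&\le\Big(\sum_{\mathcal T(s,Q)}m_\sT\Big)^{q-2}\sum_{\mathcal T(s,Q)}m_\sT^{2-q}\|u_\sT(s,\cdot)\|_{L^q}^q.
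\end{align*}
Sum over a tiling by cubes $Q$, in which each cell is counted $\cO(1)$ times, and integrate over $s\in I$. Then \eqref{eq_count} and \eqref{eq_tube} give \eqref{eq_I}.
\end{proof}

Apply Proposition \ref{prop_removal} with $r=q_1$, for $q_1$ arbitrarily close to $2n/d$, and use \eqref{eq_triv} when $K\ge h^{-1/2}$. We obtain $\|T_t\|_{p\to q}\lesssim K^{b_n}$ for all $t\ge0$, in the rectangle
\[
\frac1q<\frac d{2n},\qquad\frac1{p'}<\frac d{nq_c}=\frac2{q_c}-\frac d{2n}.
\]
By \eqref{eq_triv}, the same bound holds in the square $\frac1q,\frac1{p'}\le\frac1{q_c}$. The convex hull of these two sets contains every pair \eqref{eq_range} with $q\le p'$. Interpolation gives \eqref{eq_goal} with $b=b_n$, and (i)$\Rightarrow$(ii) is proved.

\section{Laplace operator. Proof of Theorem \ref{thm_sharp} and of Theorem \ref{thm_equiv}, necessity}\label{sec_examples}

Here $a=0$. By duality we may again assume that $q_*=q$.

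\subsection{A lower bound}
Fix $y\in M$ and a smooth function $\chi\ge0$ on $S^*_yM$ with connected support. Suppose that $M$ contains an isometric copy of the Euclidean ball $B(0,4t_1)$. We consider times $\ell\ge4t_1$ at which the geodesics from $y$ arrive in this ball in the form
\begin{equation}\label{eq_arrive}
\Phi_\ell(y,\omega)=(\nabla F(\theta),\theta),\qquad\theta=\Theta(\omega),\qquad\omega\text{ near }\supp\chi.
\end{equation}
Here $\Theta$ is a diffeomorphism onto an open subset of $S^d$, and $F$ is smooth and homogeneous of degree one on $\R^n\setminus\{0\}$, with $|\nabla F|\le t_1/4$. Let $\chi_\Theta=(\chi\,|\det d\Theta|^{-1/2})\circ\Theta^{-1}$.

\begin{lem}\label{lem_lower}
Assume that \eqref{eq_main} holds for $\tau=\lambda+i\beta$ and all large $\lambda$, where $\beta>0$. There is $C$, independent of $\ell$, such that \eqref{eq_arrive} implies
\[
\|E(\chi_\Theta e^{-i\lambda F})\|_{L^q(B(0,R))}\le Ce^{\beta\ell}+C_\ell R^{n/q}\lambda^{-1}
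\]
for large $\lambda$ and $R\le t_1\lambda/4$.
\end{lem}

\begin{proof}
By symmetry and compactness, \eqref{eq_main} holds on the whole line $\Im\tau=\beta$. Write $\mathsf P=\sqrt{-\Delta_g}$, so that $P(\tau)^{-1}=\int_0^\infty e^{i\tau t}\mathsf P^{-1}\sin(t\mathsf P)\,dt$. Let $\rho\in C_0^\infty((-t_1,t_1))$ equal $1$ on $[-t_1/2,t_1/2]$. Fourier inversion for the function $\rho(t-\ell)e^{\beta t}$ gives
\begin{equation}\label{eq_window}
\Big\|\int\rho(t-\ell)e^{i\lambda t}\,\frac{\sin t\mathsf P}{\mathsf P}\,dt\Big\|_{L^p\to L^q}\le Ce^{\beta\ell}\lambda^{n(\frac1p-\frac1q)-2}.
\end{equation}
Put $h=1/\lambda$. Let $Y$ be a semiclassical pseudodifferential operator, microsupported near $S^*M$, whose symbol over $y$ is $\chi(\xi/|\xi|)$ for $|\xi|$ near $1$ and is supported in these directions. Apply \eqref{eq_window} to $h\mathsf PY\delta_y$, whose $L^p$ norm is $\cO(h^{-n/p'})$. The term containing $e^{it\mathsf P}$ is negligible, by integration by parts in $t$. We get
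\begin{equation}\label{eq_u}
\|u\|_{L^q}\le Ce^{\beta\ell}h^{-d+n/q}+C_\ell h,\qquad u=\int\rho(t)e^{it(\lambda-\mathsf P)}e^{-i\ell\mathsf P}Y\delta_y\,dt.
\end{equation}
The operator $\mathsf P$ has vanishing subprincipal symbol. So the principal symbol of $e^{-i\ell\mathsf P}Y\delta_y$ is obtained by transporting the initial half-density along the flow, up to a constant Maslov factor \cite{DuG}. By \eqref{eq_arrive},
\[
e^{-i\ell\mathsf P}Y\delta_y(x)=(2\pi h)^{-n}\int e^{i(x\cdot\xi-F(\xi))/h}\alpha(\xi;h)\,d\xi+\cO(h^\infty),
\]
where $\alpha=c\,\chi_\Theta+\cO(h)$ on $|\xi|=1$, with $|c|=1$. For $|t|\le t_1$ this wave stays in the Euclidean ball, where $e^{-it\mathsf P}$ acts as the multiplier $e^{-it|\xi|/h}$. Stationary phase in $(t,|\xi|)$ gives
\[
u(hx)=c(2\pi h)^{-d}\big(E(\chi_\Theta e^{-i\lambda F})(x)+\cO_\ell(h)\big),\qquad|x|\le t_1\lambda/4.
\]
Together with \eqref{eq_u}, this proves the lemma.
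\end{proof}

\subsection{A self-focal point. Proof of Theorem \ref{thm_sharp}}
We construct a point to which a cone of geodesics returns, with its directions contracted at almost the maximal rate.

For large $\ell$, there is a smooth function $f>0$ on $(0,\ell)$ with $|f''|\le f$ such that
\[
f(r)=r\ \text{ near }0,\qquad f(r)=\sigma(\ell-r)\ \text{ near }\ell,\qquad\log(1/\sigma)\ge\ell-C.
\]
To see this, solve $f''=\mathcal Vf$ with a smooth $\mathcal V$ taking values in $[-1,1]$. Start with $\mathcal V=0$, pass to $\mathcal V=-1$, and then pass to $\mathcal V=1$. By continuity, the last transition can be timed to end exactly when $f'/f=-1$. Then $f=ce^{-r}$ on an interval whose length we may choose freely. Finally return to $\mathcal V=0$ over a short interval.

On $(0,\ell)\times\{x\in\R^d:|x|<1\}$ consider the metric
\[
g_1=dr^2+\frac{f(r)^2|dx|^2}{(1+f'(r)^2|x|^2/4)^2}.
\]
The curves $x=\mathrm{const}$ are geodesics. On the axis $x=0$, the $O(d)$ symmetry shows that the curvature operator is diagonal. Its eigenvalue is $-f''/f$ on the planes containing $\p_r$. By the Gauss equation, it is $f'^2/f^2-f'^2/f^2=0$ on the planes orthogonal to $\p_r$. All sectional curvatures on the axis therefore lie in $[-1,1]$.

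Let
\[
\Sigma(x)=(1+|x|^2/4)^{-1}(1-|x|^2/4,\,x)\in S^d
\]
be the stereographic parametrization. Near the two ends, the maps $(r,x)\mapsto r\Sigma(x)$ and $(r,x)\mapsto-(\ell-r)\Sigma(-\sigma x)$ are isometries into $\R^n$. Use them to attach both ends to one small Euclidean ball, with center $y$. The axis becomes a closed geodesic of length $\ell$ with trivial holonomy. The geodesic that leaves $y$ in the direction $\Sigma(x)$ returns to $y$ at time $\ell$ in the direction $\Sigma(-\sigma x)$.

In Fermi coordinates $(s,x')$ along the closed geodesic we have $g_1=g_0+\cO(|x'|^2)$, where $g_0=ds^2+|dx'|^2$. Regard $g_0$ as the flat metric on $(\R/\ell\mathbb Z)\times\mathbb T^d$, and define
\[
g=g_0+\vartheta\Big(\frac{\log|x'|}{\log\varsigma}\Big)(g_1-g_0).
\]
Here $0<\varsigma\ll1$, and $\vartheta$ is smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $g=g_1$ for $|x'|\le\varsigma^2$ and $g=g_0$ for $|x'|\ge\varsigma$. The $j$th derivatives of the cutoff are $\cO(|x'|^{-j}/|\log\varsigma|)$ for $j=1,2$. Hence the curvature tensor of $g$ is the cutoff times that of $g_1$ on the axis, up to an error that tends to $0$ with $\varsigma$.

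Given $\mu>1$, we may thus assume that all sectional curvatures of $g$ are at most $\mu^2$ in modulus. For a Jacobi field $\mathsf J$, the quantity $\mathsf E=\mu^2|\mathsf J|^2+|\mathsf J'|^2$ then satisfies $|\mathsf E'|\le2\mu\mathsf E$. So $\Lambda\le\mu$. The closed geodesic shows that $\Lambda\ge\ell^{-1}\log(1/\sigma)>0$.

Take $\chi\not\equiv0$ supported in a sufficiently small cap about $\Sigma(0)$. For every $k\ge1$, \eqref{eq_arrive} holds at time $k\ell$, with $F=0$ and $\Theta(\Sigma(x))=\Sigma((-\sigma)^kx)$. The function $\chi_\Theta\ge0$ is supported in a cap of radius $C\sigma^k$, and $\int\chi_\Theta\ge c\sigma^{kd/2}$. As in the Knapp example, $|E\chi_\Theta|\ge\frac12\int\chi_\Theta$ on a box of volume $c\sigma^{-k(n+1)}$. Let $\lambda\to\infty$ and then $R\to\infty$ in Lemma \ref{lem_lower}. We obtain
\[
c\,\sigma^{-k(\frac{n+1}q-\frac d2)}\le\|E\chi_\Theta\|_{L^q}\le Ce^{\beta k\ell},
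\]
with constants independent of $k$. Therefore
\[
\beta\ge\kappa(q)\,\ell^{-1}\log(1/\sigma)\ge\kappa(q)(1-C/\ell)\,\Lambda/\mu.
\]
Taking $\ell$ large and $\mu$ close to $1$ proves Theorem \ref{thm_sharp}.

\subsection{An imperfect lens. Proof of (iii)$\Rightarrow$(i)}
Let $F$ be smooth and homogeneous of degree one, and small in $C^2(S^d)$. The map $(s,\theta)\mapsto\nabla F(\theta)-s\theta$ embeds $[\frac12,2]\times S^d$ in $\R^n$. By homogeneity, $\theta\cdot d(\nabla F)=0$. So the Euclidean metric pulls back to $ds^2+\gamma_s$, where $\gamma_s$ is a family of metrics on $S^d$. Let $\mathcal D\subset\R^n$ be the domain bounded by the hypersurface $s=1$.

Glue the unit ball of $\R^n$ and $\mathcal D$ to the two ends of the cylinder $[1,2]\times S^d$. Give the cylinder a metric $dr^2+g_r$, with $g_r=r^2g_{S^d}$ near $r=1$ and $g_r=\gamma_{3-r}$ near $r=2$. This is a smooth metric on $S^n$. If $y$ is the center of the unit ball, then \eqref{eq_arrive} holds with $\ell=3$, $t_1=1/8$, $\chi=1$ and $\Theta=\mathrm{id}$.

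Assume (iii), and let $q>2n/d$ be close to $2n/d$. By Lemma \ref{lem_lower}, every such $F$ satisfies
\begin{equation}\label{eq_F}
\|E(e^{-i\lambda F})\|_{L^q(B(0,R))}\le C_F(1+R^{n/q}\lambda^{-1}),\qquad\lambda\ge C_F,\quad R\le\lambda/32.
\end{equation}
We deduce that $E:L^\infty(S^d)\to L^q(\R^n)$ is bounded. Suppose not. Then, for every open cap $\mathcal C$,
\begin{equation}\label{eq_cap}
\sup\big\{\|E(e^{-i\vartheta}-1)\|_{L^q}:\vartheta\in C_0^\infty(\mathcal C;\R)\big\}=\infty.
\end{equation}
Indeed, a finite bound would extend by Fatou's lemma to all real measurable $\vartheta$ supported in $\mathcal C$. The choice $\vartheta=\pi1_{\mathcal C}$ would bound $E1_{\mathcal C}$. Every function of modulus at most $1$ is an average of two unimodular functions, so $E$ would be bounded on $L^\infty(\mathcal C)$. By rotation, it would be bounded on $L^\infty(S^d)$.

Choose disjoint caps $\mathcal C_j$. By \eqref{eq_cap}, there are $\vartheta_j\in C_0^\infty(\mathcal C_j;\R)$ and $R_j\ge1$ with
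\[
\|E(e^{-i\vartheta_j}-1)\|_{L^q(B(0,R_j))}\ge2j.
\]
Choose $\lambda_j\ge jR_j^n$ inductively, so large that
\[
\|\vartheta_j\|_{C^{j+2}}\le c2^{-j}\lambda_j,\qquad\lambda_iR_i^n\|\vartheta_j\|_{L^\infty}\le2^{-j}\lambda_j\quad(i<j),
\]
where $c$ is small. Set $F_0=0$, and suppose that $F_{j-1}$ has been defined, with support in the first $j-1$ caps. The two functions $e^{-i\lambda_jF_{j-1}}$ and $e^{-i\lambda_j(F_{j-1}+\vartheta_j/\lambda_j)}$ differ by $e^{-i\vartheta_j}-1$. So one of the choices $F_j=F_{j-1}$ and $F_j=F_{j-1}+\vartheta_j/\lambda_j$ satisfies
\[
\|E(e^{-i\lambda_jF_j})\|_{L^q(B(0,R_j))}\ge j.
\]
The limit $F=\lim F_j$ is smooth and small in $C^2$, and $\lambda_jR_j^n\|F-F_j\|_{L^\infty}\le1$. Hence $\|E(e^{-i\lambda_jF})\|_{L^q(B(0,R_j))}\ge j-C$, which contradicts \eqref{eq_F}.

Thus $E:L^\infty(S^d)\to L^q(\R^n)$ is bounded for $q$ arbitrarily close to $2n/d$. By Bourgain's factorization argument \cite{Bou}, boundedness of $E$ from $L^\infty$ to $L^q$ implies its boundedness from $L^{\tilde q}$ to $L^{\tilde q}$ for every $\tilde q>q$. This gives \eqref{eq_R} and completes the proof of Theorem \ref{thm_equiv}.

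\end{document}
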